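\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Jac}{Jac}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\begin{document}
\title{The gonality of curves of bicritical maps with a periodic critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the gonality of the curve $\Per_{d,n}$ of degree-$d$ bicritical rational maps with a marked $n$-periodic critical point, for every $n\ge5$ and all $d$ sufficiently large in terms of $n$. The answer is an explicit polynomial in $d$; for prime $n$ it is $(d^{n-2}-d)/(d+1)$. This extends the value $d-1$ found by Ramadas and Silversmith for $n=4$. For $n\ge6$ we also list the maps of minimal degree. They need not include a cross-ratio of four points of the cycle, and the first exception is $n=12$.
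\end{abstract}
\maketitle

\section{Introduction}

\subsection{The curves $\Per_{d,n}$}
A rational map of degree $d\ge2$ is \emph{bicritical} if it has only two critical points \cite{Mil}. Marking one of them, and requiring it to have exact period $n$, defines a smooth affine curve $\Per_{d,n}$. These are basic examples of critical-orbit-relation curves. Their \emph{gonality}, the least degree of a nonconstant map to $\P^1$, controls their points of small degree: a curve over a number field with infinitely many points of degree at most $e$ has gonality at most $2e$ \cite{Fre}. The closest earlier results are the following.
\begin{itemize}
\item Ramadas and Silversmith \cite{RS} proved that $\Per_{d,4}$ is a punctured smooth plane curve of degree $d$, so that it has gonality $d-1$. They also identified the genus-one curve $\Per_{2,5}$. In both cases they found that a forgetful map to $M_{0,4}$ has minimal degree.
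\item For $d=2$, Kiwi \cite{Kiw25} computed the Euler characteristic in every period, and Ramadas \cite{Ram} proved irreducibility for $n\le19$.
\item For the related dynatomic curves, Doyle and Poonen \cite{DP} proved that the gonality tends to infinity in the family $z^d+c$. Ji and Xie \cite{JX} treat more general one-parameter families.
\end{itemize}

\subsection{Summary of results}
Let $\mu$ be the M\"obius function, with $\mu(n/2)=0$ for odd $n$. Define the integers
\[
h=\frac1{d^2-1}\sum_{k\mid n}\mu(n/k)\,d^{k-1},\qquad H=\frac{h+\mu(n)}{d}.
\]

\begin{thm}\label{thm:main}
For every $n\ge5$ there is $d_0(n)$ such that, for $d\ge d_0(n)$, the curve $\Per_{d,n}$ is irreducible and
\[
\gon(\Per_{d,n})=(d-1)H-
\begin{cases}
d-1&\text{if }\mu(n)=1\text{ or }\mu(n/2)=-1,\\
1&\text{if }4\mid n\text{ and }\mu(n/2)=1,\\
0&\text{otherwise.}
\end{cases}
\]
\end{thm}

For $n=5,6,7$ the values are $d(d-1)$, $d^2(d-1)$ and $d(d-1)(d^2+1)$. To describe the maps that attain them, place the marked critical point at $\infty$ and the other at $0$. Write the cycle as $\infty\mapsto x_1\mapsto\dots\mapsto x_{n-1}\mapsto\infty$.

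\begin{thm}\label{thm:list}
Let $n\ge6$ and $d\ge d_0(n)$. Up to automorphisms of $\P^1$, the maps $\Per_{d,n}\to\P^1$ of minimal degree are exactly the functions $L_1/L_2$ of least degree in Table \ref{tab}.
\end{thm}

\begin{table}[h]
\centering
\begin{tabular}{c|c|c|c|c}
Row&$L_1$&$L_2$&$\zeta=1$&$\zeta\ne1$\\\hline
1&$x_3-x_1$&$x_2-x_1$&$0$&\\
2&$x_4-x_1$&$x_2-x_1$&$(d-1)\mu(n/2)$&\\
3&$x_{n-1}-\zeta x_1$&$x_2-x_1$&$0$&$-\mu(n)$\\
4&$x_{n-2}-\zeta x_1$&$x_2-x_1$&$(d-1)\mu(n/2)$&$-\mu(n)-\mu(n/2)$\\
5&$x_{n-2}-\zeta x_{n-1}$&$x_2-x_1$&$0$&$-\mu(n)$\\
6&$x_{n-2}-\zeta x_1$&$x_{n-1}-\xi x_1$&$0$&$-\mu(n)$\\
7&$x_{n-2}-\zeta x_1$&$x_{n-1}-x_2$&$-(d-1)\mu(n)$&$0$
\end{tabular}
\medskip
\caption{The values of $\deg(L_1/L_2)-(d-1)H$. Here $\zeta^d=\xi^d=1$ and $\xi\ne1$.}\label{tab}
\end{table}

\begin{cor}\label{cor:forget}
Let $n\ge5$ and $d\ge d_0(n)$. Some cross-ratio of four points of the cycle has minimal degree, with exactly two families of exceptions: $n$ odd with $\mu(n)=1$, and $4\mid n$ with $\mu(n/2)=1$.
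\end{cor}

\begin{rem}
We do not compute $d_0(n)$. The degrees in Table \ref{tab} are proved for all $d\ge2$, but their minimality is proved only for large $d$. In particular, we do not determine the gonality for $d=2$ and $n\ge6$. At $(d,n)=(2,5)$ the formula gives the correct value $2$.
\end{rem}

\subsection{Comparison with complete intersections}
The coordinates $x_j$ embed $\Per_{d,n}$ in $\P^{n-2}$, where it satisfies $n-3$ equations of degree $d+1$. For smooth complete intersections, Lazarsfeld \cite{Laz} bounded the gonality from below, and Hotchkiss, Lau and Ullery \cite{HLU} gave conditions under which linear projections compute it. Those results do not apply here, because our equations have many excess components at infinity.

We show that a form of bounded degree removes the effect of these components, and deduce that minimal maps are linear projections (Section \ref{sec:linear}). Their centers are defined by binomials (Section \ref{sec:binomial}), and we compare the binomial centers by enumerating punctures (Section \ref{sec:degrees}).

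The parabolic return map of Section \ref{sec:return} goes back to Stimson \cite{Sti} and Epstein \cite{Eps}. Its non-archimedean form is due to Kiwi \cite{Kiw14} for $d=2$ and to Nie and Pilgrim \cite{NP} in general. For $d=2$, related counts appear in \cite{KR}, and \cite{Kiw25} measures transversality at the punctures exactly. We need only a bound independent of $d$, which comes from Khovanskii's theory of fewnomials \cite{Kho}.

\subsection{Notation and conventions}
We work over $\C$, fix $n\ge5$, and put $m=n-4$. Implied constants depend only on $n$, and ``bounded'' means $O(1)$. From Section \ref{sec:linear} on, $d$ is large unless stated otherwise. Note that $h=d^{m+1}+O(d^{m-1})$. We write $\Omega$ for the group of $d$th roots of unity and $\varphi$ for Euler's function. A \emph{form} is a homogeneous polynomial in $x_1,\dots,x_{n-1}$.

For Puiseux series in $t$ we normalize $\ord t=1$, and $\bar y\in\C\cup\{\infty\}$ denotes the residue of $y$. We write $y\approx y'$ if $y=y'$ or $\ord(y-y')>\ord y$.

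\section{Two models of $\Per_{d,n}$}

\subsection{Setup}
A bicritical map with a marked non-fixed critical point is conjugate to
\[
f(z)=v+\frac{t}{z^d-u},\qquad t\ne0,
\]
for a unique point $(v:u:t)\in\P(1,d,d+1)$. Put $a=v^d-u$. In the coordinate $y=t/(z-v)$ the map is $F(y)=a+(v+t/y)^d-v^d$. Let $x_j=f^j(\infty)$, $y_j=F^j(0)$ and $w_j=y_j/t$. Then $x_1=v$, $y_2=a$, and
\begin{equation}\label{eq:basic}
w_j=\frac1{x_j-x_1},\qquad x_j^d=u+y_{j+1}.
\end{equation}
We have $y_j=P_j/P_{j-1}^d$, where $P_1=1$, $P_2=a$ and $P_{j+1}=(vP_j+tP_{j-1}^d)^d-uP_j^d$. By induction, consecutive $P_j$ have no common zero with $t\ne0$. Also $P_j$ is monic in $a$ of degree $1+d+\dots+d^{j-2}$, and it is a power of $a$ modulo $t$.

We use Thurston--Epstein transversality: the equation $y_k=0$ has nonzero differential along $\Per_{d,k}$ (see \cite{LSS}, and \cite[Section 2.1]{RS}). Since $0$ is critical, $y_{kl}/y_k$ is a unit near $\Per_{d,k}$. So $P_n=\prod_{1<k\mid n}\Phi_k$ is squarefree, where $\Phi_k$ defines $\Per_{d,k}$, and $\deg_a\Phi_n=(d+1)h$.

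The curve $\Phi_n=0$ avoids the singular points of $\P(1,d,d+1)$ and meets $t=0$ only at $(1:1:0)$. Let $C$ be its normalization. The line bundle $\cO(1)$ has degree $h$ on $C$, and we trivialize it at the punctures by setting $v=1$. Let $R$ be the set of Puiseux series $a=\alpha(t)$ that solve $\Phi_n=0$ with $v=1$. The total order of a rational section $s$ of $\cO(e)$ at the punctures is $\sum_{\alpha\in R}\ord s(\alpha)$.

\subsection{Equations in the coordinates $x_j$}
The affine cone $Y$ over $\Per_{d,n}$ is defined, as a scheme, by $t\ne0$ and
\begin{equation}\label{eq:system}
(x_{j+1}-x_1)(x_j^d-x_{n-1}^d)=t,\qquad 1\le j\le n-2.
\end{equation}
It is smooth, and finite over the $(v,t)$-plane minus $\{t=0\}$. Let $\Jac$ be the Jacobian determinant of \eqref{eq:system} with respect to $x_2,\dots,x_{n-1}$. It is a form of degree $(n-2)d$, and $dv\wedge dt/\Jac$ is a nowhere vanishing $2$-form on $Y$. Finally, put
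\[
\Delta=\prod_{j=2}^{n-1}(x_j-x_1).
\]

\section{Local analysis at the punctures}

In this section $v=1$.

\subsection{The return map}\label{sec:return}
If $\ord y<1$, then $F(y)-a\approx dt/y$. If $\ord(1+t/y)\le0$, then $F'(y)=-dt(1+t/y)^{d-1}/y^2$ is constant up to $\approx$ on the disc $\{y'\approx y\}$. The residue characteristic is zero, so on this disc
\begin{equation}\label{eq:sim}
F(y')-F(y)\approx F'(y)(y'-y).
\end{equation}

Let $\alpha$ be a root of $P_n$. An index $j\ge2$ is a \emph{return} if $\ord y_j\ge1$, or equivalently $\bar x_j\ne1$. A return is \emph{bad} if $\bar x_j\in\Omega$, and \emph{good} otherwise. Let $q\le n$ be the first return, and set
\[
g(w)=\frac{d}{(1+1/w)^d-1},\qquad g_A=A+g.
\]

\begin{lem}\label{lem:return}\leavevmode
\begin{enumerate}
\item[(a)] We have $\ord y_j=\frac12$ for $2\le j<q$. The root $\alpha$ lies in one of $\varphi(q)$ closed discs, called \emph{$q$-discs}. Each is mapped isomorphically onto the closed unit disc by $w_q$.
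\item[(b)] After a good return $j$, the next return is $j+q$, and $w_{j+q}-w_q\approx g(w_j)$. Moreover $\ord y_{j+1}=-d\ord w_j$, and $\ord y_l=\frac12$ for $j+1<l<j+q$.
\item[(c)] After a bad return $j$ with $\bar x_j=\zeta$, the next return is $j+s$ with $1\le s<q$, and $\ord y_l=\frac12$ in between. Moreover $w_j$ is an analytic function of $(w_q,w_{j+s})$. This function depends only on the $q$-disc, $\zeta$ and $s$, and has constant reduction $1/(\zeta-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\ord\alpha<\frac12$, then $y_j\approx\alpha$ for all $j\ge2$, which is impossible. So $\alpha/\sqrt{dt}$ has a finite residue $\eta$, and in the coordinate $y/\sqrt{dt}$ the map $F$ reduces to $M(z)=\eta+1/z$. For the moment let $q\ge2$ be the first index with $\ord y_q>\frac12$. Then $0$ has exact period $q$ under $M$, and $M^q$ is the identity.

As a function of $\eta$, the numerator of $M^q(0)$ is a Chebyshev polynomial with the simple roots $2\sqrt{-1}\cos(\pi k/q)$, $0<k<q$. Exact period $q$ means $\gcd(k,q)=1$. So $\alpha$ lies in one of $\varphi(q)$ open discs, each mapped isomorphically onto $\{\ord>\frac12\}$ by $y_q$.

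Since $M^2(z)=\eta+z+O(z^2)$, we have $(M^{q-2})'(\eta)=1$. Hence
\begin{equation}\label{eq:transit}
F^{q-2}(y)-y_q\approx y-y_2\qquad\text{if }\ord(y-y_2)>\tfrac12.
\end{equation}
If $\frac12<\ord y<1$, then $F^2(y)-y_2\approx y$, so $F^q(y)-y_q\approx y$. Thus $\ord y_q<1$ would give $y_{kq}\approx ky_q$ for all $k$, contradicting $y_{nq}=0$. This proves (a). It also shows that $F^q(y)\approx y$ when $\frac12<\ord y<1$, so such points never reach $0$. Neither do points with $0<\ord y<\frac12$, since $F^{q-1}$ sends them into the former range.

If $j$ is good, then $y_{j+1}\approx x_j^d-1$ and $y_{j+2}-y_2\approx tg(w_j)$. So (b) follows from \eqref{eq:transit}.

If $j$ is bad, then $\ord y_{j+1}>0$, so the order stays equal to $\frac12$ until the next return $j+s$. For $0<k<s$, the residue of $y_{j+s-k}/\sqrt{dt}$ is $M^{-k}(0)$. Since $M^{1-q}(0)=\infty$, we get $s<q$. By \eqref{eq:sim}, $y_{j+1}$ is obtained from $y_{j+s}$ by a fixed branch of $F^{1-s}$, and $x_j=\zeta(u+y_{j+1})^{1/d}$.
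\end{proof}

\subsection{Enumeration of the roots}
A \emph{string} is a tuple $(i_2,\dots,i_{n-1})\in\Omega^{n-2}$; we set $i_1=1$. Let $r_j$ be the number of consecutive entries equal to $1$ immediately after position $j$.

\begin{prop}\label{prop:code}
There is a bijection between the roots of $P_n$ and the pairs consisting of a string and a $q$-disc with $q\mid r_1+2$, with the following properties. Each root lies in the disc assigned to it. An index $2\le j<n$ is a good return if and only if $q\mid r_j+1$. For all other $j<n$ we have $\bar x_j=i_j$.
\end{prop}

\begin{proof}
The returns divide the positions $q,\dots,n-1$ into \emph{blocks}: good blocks of length $q$, and bad blocks labelled by $(\zeta,s)$. Fix a $q$-disc and a sequence of blocks, $\gamma$ of which are good. Parts (b) and (c) of Lemma \ref{lem:return} give a square system of equations for the $w_j$, where $j<n$ runs over the returns. With $\bar w_n=0$, its reduction is
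\begin{equation}\label{eq:reduced}
\bar w_{j+q}=\bar w_q+g(\bar w_j)\quad(j\text{ good}),\qquad \bar w_j=1/(\zeta-1)\quad(j\text{ bad}).
\end{equation}

Suppose that the sequence starts with exactly $l$ good blocks. Then $A=\bar w_q$ solves $g_A^{l+1}(0)=\text{const}$. The left side has degree $d^l$ in $A$: by induction, it is asymptotic to $(l+1)A$ at infinity and has $d^l-1$ finite poles. Given $A$, we solve the other equations from right to left, with $d$ solutions for each good block. So \eqref{eq:reduced} has $d^\gamma$ solutions counted with multiplicity, and at most $d^\gamma$ roots have this sequence of blocks.

Now put $1$ in positions $2,\dots,q-1$. Spell a bad block as $(\zeta,1,\dots,1)$, and a good block as $(*,1,\dots,1)$ with $*\in\Omega$ arbitrary. This gives $d^\gamma$ strings, and each string with $q\mid r_1+2$ arises from exactly one sequence of blocks. The total number of pairs is
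\[
\sum_{\text{strings}}\ \sum_{1<q\mid r_1+2}\varphi(q)=\sum_{\text{strings}}(r_1+1)=1+d+\dots+d^{n-2}.
\]
This is the number of roots of $P_n$, so each bound $d^\gamma$ is attained.
\end{proof}

The strings with no entry $1$ form the \emph{grid} $(\Omega\setminus\{1\})^{n-2}$. The corresponding roots lie in $R$, and we call them \emph{ordinary}. At an ordinary root, $\Jac$ and $\Delta$ are units and $t$ is a local parameter. The other roots in $R$ are \emph{special}. There are $O(h)$ of them, and each has $\ord\Delta\ge\frac12$ by Lemma \ref{lem:return}. Let $S$ be the part of the divisor of $t$ supported at the special punctures, so that $\deg S=O(h)$.

\begin{obs}\label{obs:grid}
A nonzero form of degree less than $d-1$ does not vanish on the whole grid. Hence it does not vanish on all of $C$.
\end{obs}

\subsection{Bounds independent of $d$}
For $\alpha\in R$ and $j<n$, put $e_j=-\ord x_j$. We call $j$ a \emph{pole} if $e_j>0$. In that case $j$ is a good return and $\ord w_j=e_j$.

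\begin{lem}\label{lem:poles}
We have $0\le e_j=O(1/d)$. None of $1,2,q,n-2,n-1$ is a pole. If $j$ is a pole, then $j+q<n$, $\bar x_{j+1}=1$ and $\bar x_{j+q}=\bar x_q\ne\infty$.
\end{lem}

\begin{proof}
Let $A=\bar w_q$. The map $g_A$ has critical points $0$ and $-1$, and a parabolic fixed point at $\infty$. The orbit of any $\bar w_j$, with $j$ a return, reaches $0$ or $\infty$ by \eqref{eq:reduced}. In particular the orbit of $0$ is finite. By Fatou's theorem a parabolic point attracts an infinite critical orbit, so the orbit of $-1$ is infinite. Thus $\bar w_j\ne-1$, which means $e_j\ge0$.

Suppose inductively that $de_l=O(1)$ for $l<j$, and that $j$ is a pole. Then $y_l$ and $F'(y_l)$ have bounded order for $2\le l<j$. If $\ord y\ge1+e_j$, then $\ord(F^2(y)-y_2)\ge1+de_j$. If $de_j$ were large, \eqref{eq:sim} would give $\ord(F^j(y)-y_j)\ge de_j-O(1)>1+e_j$. Then $y_{kj}\approx y_j\ne0$ for all $k$, which is absurd. For $j=q$, the same contradiction follows from \eqref{eq:transit} as soon as $e_q>0$. The remaining claims follow from Lemma \ref{lem:return}(b).
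\end{proof}

\begin{lem}\label{lem:few}\leavevmode
\begin{enumerate}
\item[(a)] Let $Q$ be a complex polynomial of bounded degree in the $x_j^{\pm1}$ and $x_j^d$. If $\alpha\in R$ and $Q(\alpha)\ne0$, then $\ord Q(\alpha)=O(1)$.
\item[(b)] A vector $(\bar x_2,\dots,\bar x_{n-1})$ with $p$ infinite entries arises from $O(d^p)$ roots in $R$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the following theorem \cite{Kho,DM}. In a family of real sets defined by polynomials, the exponential function, and sine and cosine on a bounded interval, the number of connected components is bounded.

Consider a sector $x_j=c_j\rho_j\exp(\sqrt{-1}\,\theta_j/d)$, with $\rho_j>0$ and $\theta_j$ bounded. On it, $x_j^d=c_j^d\rho_j^d\exp(\sqrt{-1}\,\theta_j)$. So \eqref{eq:system} belongs to one such family, with $d$, $c_j$ and $c_j^d$ regarded as independent parameters. For a fixed small $t$, the roots in (b) give distinct isolated solutions lying in $O(d^p)$ sectors. This proves (b).

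For (a), let $\nu=\ord Q(\alpha)\ne0$, and let $t$ go once around a small circle. By Lemma \ref{lem:poles}, the branch $\alpha$ stays in one sector. It passes through at least $2|\nu|-2$ isolated points of the set defined by \eqref{eq:system}, $|t|=\text{const}$ and $\operatorname{Re}Q=0$. So $\nu$ is bounded.
\end{proof}

A linear form \emph{vanishes at $\alpha$} if it has positive order there.

\begin{lem}\label{lem:count}
Only $O(d^{m-2})$ roots in $R$ have two or more poles. For $r\le4$, any $r$ independent linear forms vanish simultaneously at $O(d^{m+2-r})$ roots in $R$.
\end{lem}

\begin{proof}
First count the roots at which no variable occurring in the forms has a pole. Fix $q$, the sets of good and bad returns, and the set of poles, of size $p$. The finite residues satisfy $\bar x_j=1$, or $\bar x_j^d=1$, or the first equation of \eqref{eq:reduced}, according to the type of $j$. So they form an isolated solution of equations of degree at most $d+2$, in an affine space of dimension $m+2-p-r$. B\'ezout's theorem and Lemma \ref{lem:few}(b) give $O(d^{m+2-r})$ roots.

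If $j<k$ are poles, this bound applies to $x_{j+1}-x_1$, $x_{k+1}-x_1$, $x_{j+q}-x_q$ and $x_{k+q}-x_q$. This proves the first claim. At a root with a single pole $j$, no linear form involving $x_j$ vanishes. The second claim follows.
\end{proof}

\section{Maps of small degree are linear projections}\label{sec:linear}

\subsection{A conductor of bounded degree}
By Lemma \ref{lem:poles}, a form of degree $e=O(d)$ is a section of $\cO(e)(cS)$ with $c$ bounded. The classical interpolation formula of Kronecker and Jacobi gives a converse.

\begin{prop}\label{prop:cond}
For every $c$ there is $K$, independent of $d$ and $e$, such that $\Delta^Ks$ is the restriction of a form for every $s\in H^0(C,\cO(e)(cS))$.
\end{prop}

\begin{proof}
Let $E_j$ be the left sides of \eqref{eq:system}. For points $x,x'$ with $x_1=x_1'=v$, write $E_j(x)-E_j(x')=\sum_{k\ge2}D_{jk}\cdot(x_k-x_k')$ with $D_{jk}$ homogeneous. Put $D=\det(D_{jk})$. Then $D(x,x)=\Jac(x)$, and $D(x,x')=0$ for distinct points of $Y$ over the same $(v,t)$. So every homogeneous regular function $s'$ on $Y$ satisfies
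\[
s'(x)=\sum_{x'}\frac{s'(x')D(x,x')}{\Jac(x')},
\]
where the sum runs over the fiber through $x$.

The right side is a polynomial in $x_2,\dots,x_{n-1}$. Its coefficients lie in $\C[v,t^{\pm1}]$, because the trace of a regular $2$-form is regular. Take $s'=\Delta^Ks$. At an ordinary root, each summand has nonnegative order. At a special root, the coefficients of $D$ have order at least $-O(1)$, and $\ord\Jac=O(1)$ by Lemma \ref{lem:few}(a). Since $\ord\Delta\ge\frac12$ there, a bounded $K$ makes all orders nonnegative. So the coefficients lie in $\C[v,t]$, and $t$ is itself a form.
\end{proof}

\begin{cor}\label{cor:irr}
The curve $C$ is irreducible.
\end{cor}

\begin{proof}
Let $s$ be locally constant with values $0$ and $1$, and let $G$ be a form representing $\Delta^Ks$. Then $G(G-\Delta^K)$ has bounded degree and vanishes on $C$. By Observation \ref{obs:grid}, $G=0$ or $G=\Delta^K$.
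\end{proof}

Contract $dv\wedge dt/\Jac$ with the Euler vector field. The result is a constant multiple of $dt/\Jac$ on $v=1$. By Lemma \ref{lem:few}(a), the canonical bundle therefore satisfies
\begin{equation}\label{eq:can}
\omega_C\cong\cO\bigl((m+1)d-2\bigr)(S'),\qquad -cS\le S'\le cS,\quad c=O(1).
\end{equation}
In particular $\deg\omega_C=O(dh)$.

\subsection{Linearity}
\begin{prop}\label{prop:linear}
Every nonconstant rational function $\psi$ on $C$ of degree at most $h$ is a ratio of linear forms.
\end{prop}

\begin{proof}
There are more than $h$ independent forms of some degree $e_0=O(d^{(m+1)/(m+2)})$. So some nonzero form $G$, viewed as a section of $\cO(e_0)(cS)$, vanishes on the polar divisor of $\psi$. Apply Proposition \ref{prop:cond} to $G\psi$ and cancel common factors. We obtain $\psi=G_1/G_2$, with $G_1,G_2$ coprime forms of degree $e=o(d)$.

Let $B=\min(\operatorname{div}G_1,\operatorname{div}G_2)$, so that $\deg\psi=eh-\deg B$. Its positive part $B^+$ has degree $O(eh)$. Put $r=\lceil\sqrt d/e\rceil$, so that $re=o(d)$. By \eqref{eq:can} and Riemann--Roch, there is $l=O(d)$ such that $rB^+$ imposes independent conditions on $H^0(\cO(l))$.

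Consider the sections $s\in H^0(\cO(l))$ for which $\Delta^Ks$ is represented by a form in the ideal $(G_1^r,G_2^r)$. This ideal is a complete intersection, so these sections form a subspace of codimension $O(r^2e^2d^m)$. Each of them has divisor at least $rB^+-c'S$, with $c'$ bounded. Therefore
\[
r\deg B^+-O(h)\le O(r^2e^2d^m).
\]
This gives $\deg B^+=o(eh)$. So $\deg\psi\ge(1-o(1))eh$, and $e=1$.
\end{proof}

\section{Linear projections with a large base locus}\label{sec:binomial}

A \emph{pencil} is a two-dimensional space $V=\langle L_1,L_2\rangle$ of linear forms. Let $\Lambda\cong\P^m$ be its zero locus, and put
\[
b(V)=\deg\min(\operatorname{div}L_1,\operatorname{div}L_2)=h-\deg(L_1/L_2).
\]
A \emph{binomial} is a form $x_j-\zeta x_k$ with $j\ne k$ and $\zeta\in\Omega$. By \eqref{eq:basic}, it has no zeros on $\Per_{d,n}$. A pencil is \emph{binomial} if it is spanned by two binomials and involves at least three variables. This section proves:

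\begin{prop}\label{prop:binomial}
There is $c=c(n)>0$ such that $b(V)\le(1-c)d^m$ for every pencil $V$ that is not binomial.
\end{prop}

\subsection{Pencils containing no binomial}
Here we regard $w_j=1/(x_j-x_1)$ as a rational function of the coordinates, with $w_n=0$.

\begin{lem}\label{lem:syz}
Suppose that $V$ contains no binomial. Let $Q_1,\dots,Q_{n-1}$ be forms of one degree, at most $d/n+O(1)$, such that on $\Lambda$
\[
\sum Q_jx_j^d=\sum Q_j=\sum Q_jw_{j+1}=0.
\]
Then every $Q_j$ vanishes on $\Lambda$.
\end{lem}

\begin{proof}
We begin with a standard Wronskian argument; compare \cite{BM}. Group the nonzero $x_j|_\Lambda$ into classes of proportional forms. We claim that the first relation holds within each class. Otherwise, on a general line we obtain a minimal linear dependence among $r$ nonzero polynomials $Q\ell^d$, where $2\le r<n$ and the linear factors $\ell$ have distinct roots. The Wronskians of any $r-1$ of them are nonzero and proportional. They are divisible by each $\ell^{d-r}$. Hence $r(d-r)\le(r-1)(d+d/n+O(1))$, which is false.

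Suppose that $E=\{j:Q_j|_\Lambda\ne0\}$ is nonempty. The $w_{j+1}$ are distinct on $\Lambda$, so $|E|\ge3$. For $j\in E$, the form $x_j|_\Lambda$ is zero or is proportional to $x_k|_\Lambda$ for another $k\in E$. At most one is zero. Since $\dim V=2$, either $|E|=3$ or $E$ consists of two proportional pairs. In both cases these relations span $V$.

The $x_j^d$ are distinct on $\Lambda$. So the relations within the classes, together with $\sum Q_j=0$, make $(Q_j)$ a multiple of a constant vector. Thus $\sum_{j\in E}c_jw_{j+1}=0$ with nonzero constants $c_j$.

By considering poles, for each $j\in E\setminus\{n-1\}$ there is another such index $k$ with $x_{j+1}-x_1=\lambda(x_{k+1}-x_1)$ on $\Lambda$. Here $\lambda\ne0,1$, so this element of $V$ has exactly three terms. That is impossible for two pairs. If $|E|=3$, it forces $E=\{1,j+1,k+1\}$, and hence $E=\{1,2,3\}$. Taking $j=3<n-1$ now gives a contradiction.
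\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:binomial} when $V$ contains no binomial]
Some $x_j-x_1$ vanishes at each special root. By Lemmas \ref{lem:few}(a) and \ref{lem:count}, the special roots contribute at most $O(d^{m-1})$ to $b(V)$. Let $B$ be the rest of the base divisor, and put $l=\lfloor d+d/n\rfloor$.

We claim that $H^0(\cO(l)(B))=H^0(\cO(l))$. Let $s$ be in the first space, and represent $\Delta^KL_is$ by a form $A_i$. Then $L_2A_1-L_1A_2$ vanishes on $C$, hence on the grid. By division, it lies in the ideal generated by the forms $(x_j^d-x_1^d)/(x_j-x_1)$. So
\[
\Delta(L_2A_1-L_1A_2)=\sum Q_jx_j^d,\qquad\sum Q_j=0,\qquad\deg Q_j\le d/n+O(1).
\]
By \eqref{eq:basic}, the form $\Delta\sum Q_jw_{j+1}$ vanishes on $C$. It is zero by Observation \ref{obs:grid}.

Lemma \ref{lem:syz} now lets us write $Q_j=L_2Q_j'-L_1Q_j''$, with $\sum Q_j'=\sum Q_j''=0$. Substituting shows that $L_1$ divides both $\Delta A_1-\sum Q_j'x_j^d$ and $\Delta\sum Q_j'w_{j+1}$. On $C$ we have $\sum Q_j'x_j^d=t\sum Q_j'w_{j+1}$. Hence $\Delta^{K+2}s=\Delta^2A_1/L_1$ is the restriction of a form. Since $\Delta$ is a unit along $B$, the claim follows.

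By Riemann--Roch, $B$ therefore imposes independent conditions on $H^0(\omega_C(-l))$. By \eqref{eq:can} and Proposition \ref{prop:cond}, it imposes independent conditions on the forms of some degree $e=md-d/n+O(1)$.

Eliminating $t$ from \eqref{eq:system} gives $m+1$ forms of degree $d+1$. Outside $\Delta=0$, their common zeros are $\Per_{d,n}$ and the grid. So $B$ maps into the scheme $Z$ of isolated zeros on $\Lambda$ of $m$ general combinations of them. Perturb these $m$ forms to a complete intersection. Then $Z$ deforms flatly to a subscheme of it. By semicontinuity, the Hilbert function of $Z$ is at most that of the complete intersection. In degree $e$ this gives
\[
\deg B\le(d+1)^m-\binom{md-e+m-1}{m}=\Bigl(1-\frac1{n^m\,m!}+o(1)\Bigr)d^m.\qedhere
\]
\end{proof}

\subsection{Pencils containing a binomial}
\begin{obs}\label{obs:circle}
A nonzero linear form in $k+1$ variables that is not a multiple of a binomial has $O(d^{k-2})$ zeros in $\{1\}\times\Omega^k$. Indeed, if it has a zero, then it has at least three terms. Fixing all but two variables leaves an equation $c_1z_1+c_2z_2=c$. For $c\ne0$ this has at most two solutions with $|z_1|=|z_2|=1$. The case $c=0$ occurs for at most a fraction $1/d$ of the choices, with at most $d$ solutions each.
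\end{obs}

\begin{proof}[Proof of Proposition \ref{prop:binomial} when $L_2$ is a binomial]
All base points are punctures. By Lemma \ref{lem:few}(a), it suffices to show that $V$ vanishes at $O(d^{m-1})$ roots. Use $L_2$ to eliminate a variable other than $x_1$ from $L_1$. If $V$ contains no $x_j-x_1$, then Lemma \ref{lem:count} handles the special roots and Observation \ref{obs:circle} handles the ordinary ones.

So let $L_2=x_{j+1}-x_1$. By Lemma \ref{lem:count}, we need only count roots at which $j+1$ is the only non-return in $[2,n-1]$. If $j=1$, then $q=3$, all residues lie in $\Omega$, and Observation \ref{obs:circle} applies. If $j\ge2$, then $q=2$, the return $j$ is good, and the other $m$ returns before $n$ are bad. Observation \ref{obs:circle} applies again, unless $L_1$ involves $x_j$.

In that case $\bar x_j$ is an affine function of the $m$ bad residues, and \eqref{eq:reduced} says that
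\[
\bar x_j^d=1+d/(\bar w_{j+2}-\bar w_2).
\]
Let $z=\bar x_2$ if $j>2$, and $z=\bar x_4$ if $j=2$. Fix the other $m-1$ bad residues. If $\bar w_{j+2}-\bar w_2$ vanishes identically in $z$, there are no solutions. Otherwise the equation reads $(c_1z+c_2)^d=\rho(z)$, with $\rho$ a nonconstant rational function of degree at most $2$.

If $c_1c_2=0$, the left side is constant on $\Omega$, so there are at most two solutions. If $c_1c_2\ne0$, the function $d\log|c_1z+c_2|-\log|\rho(z)|$ is nonconstant on the unit circle. Its derivative is rational of bounded degree, so it has $O(1)$ zeros by Rolle's theorem. Lemma \ref{lem:few}(b) completes the proof.
\end{proof}

\section{The degrees of binomial pencils}\label{sec:degrees}

For a binomial pencil, $b(V)$ is the sum over $R$ of $\min(\ord L_1,\ord L_2)$. We call this minimum the \emph{contribution} of the root. If $\bar x_j=\zeta\bar x_k\in\Omega$ with $\zeta\in\Omega$, then \eqref{eq:basic} gives
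\begin{equation}\label{eq:shift}
\ord(x_j-\zeta x_k)=\ord(y_{j+1}-y_{k+1}).
\end{equation}

\subsection{Computation of Table \ref{tab}}\label{sec:exact}
In this subsection $d\ge2$ is arbitrary. By the proof of Proposition \ref{prop:code}, the number of roots of $P_k$ in one $q$-disc is the coefficient of $z^k$ in
\[
U_q=\frac{z^q}{1-(d-1)(z+\dots+z^{q-1})-dz^q}=\frac{1-z}{1-dz}\cdot\frac{z^q}{1-z^q}.
\]
Put $U=\frac12\sum_{q\ge3}\varphi(q)U_q$. The identity $\sum_{q\ge1}\varphi(q)z^q/(1-z^q)=z/(1-z)^2$ gives
\[
U=\frac{z^3}{(1-dz)(1-z^2)},\qquad U_2=U/z-U,\qquad(1+z+z^2)U_3=(1-z^2)U.
\]
To pass to exact period $n$, write $[\sum c_kz^k]=\sum_{k\mid n}\mu(n/k)c_k$. This operation kills $2$-periodic sequences. Hence
\[
[U/z]=dh,\qquad[U]=h,\qquad[zU]=H,\qquad[z^2U]=H':=(H+\mu(n/2))/d.
\]

\subsubsection*{Row 1}
The function is $y_2/y_3$. It has order $1$ where $q=2$ and $2$ is good, and it has no other zeros. Its degree is $[U_2-(d-1)zU_2]=(d-1)H$. Its poles have order $e_3$ for $q=2$ and $\frac12$ for $q=3$. So $\sum_Re_3=(d-1)H-[U_3]$.

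\subsubsection*{Row 2}
The function $y_2/y_4$ vanishes exactly where $3$ is good. Its order there is $1+de_3$ if $q=2$, and $\frac12$ if $q=3$. Its degree is
\[
(d-1)[zU_2-(d-1)z^2U_2]+d\sum_Re_3+[U_3-(d-1)(z+z^2)U_3]=d(d-1)H'.
\]

\subsubsection*{Rows 3--5}
The variables have no poles, so $b(V)$ is half the number of roots with $q\ge3$ at which $L_1$ vanishes. Sort these roots by their last blocks. Half the number with $(\bar x_{n-2},\bar x_{n-1})=(\zeta,\xi)$ is
\[
\begin{cases}
[z^2U]=H'&\text{if }\zeta\ne1,\\
[zU-(d-1)z^2U]=H'-\mu(n/2)&\text{if }\zeta=1\ne\xi,\\
[U-(d-1)(z+z^2)U]=H'-\mu(n/2)-\mu(n)&\text{if }\zeta=\xi=1.
\end{cases}
\]
Sum over the $d$ relevant pairs and subtract from $h=dH-\mu(n)$. This gives the entries.

\subsubsection*{Row 6}
A root with $(\bar x_{n-2},\bar x_{n-1})=(\zeta,\xi)$ contributes $\ord y_2$, by \eqref{eq:shift}. So $b(V)=[z^2(U+U_2)]=H$ for $\zeta\ne1$. For $\zeta=1$ we get $b(V)=[z(U+U_2)]-(d-1)H=H-\mu(n)$.

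\subsubsection*{Row 7}
The first and last equations of \eqref{eq:system} give
\[
x_{n-2}^d-x_1^d=(x_{n-1}-x_2)\prod_{\xi\in\Omega\setminus\{1\}}(x_{n-1}-\xi x_1).
\]
So for fixed $\zeta$, the base divisors of row 7 and of the $d-1$ pencils of row 6 add up to the divisor of $x_{n-2}-\zeta x_1$. That divisor has degree $h$, and the entries follow.

\subsection{Enumeration of the remaining pencils}
\begin{prop}\label{prop:enum}
Let $V$ be a binomial pencil. If $n=5$, then $b(V)\le d+1$. If $n\ge6$, then
\[
b(V)\le d^m-d^{m-1}+O(d^{m-2}),
\]
unless $V$ is in Table \ref{tab} or is one of the following:
\begin{align*}
n=6:\quad&\langle x_3-\zeta x_1,\ x_4-x_2\rangle,\quad\langle x_3-x_2,\ x_4-x_3\rangle,\\
&\langle x_3-x_1,\ x_5-x_1\rangle,\quad\langle x_4-x_3,\ x_2-x_1\rangle;\\
n=7:\quad&\langle x_4-x_1,\ x_5-x_2\rangle.
\end{align*}
\end{prop}

\begin{proof}
If $n\ge6$, assume that $V$ is not in Table \ref{tab}. Let $I$ be the set of indices occurring in $V$. Put $J=\max I$ and $p=|I\cap[3,n-3]|$. Call $j,k$ \emph{related} if $V$ contains a binomial $x_j-\zeta x_k$. Let $T$ be the set of the $d^m$ strings on which $V$ vanishes. A set of $O(d^{m-2})$ roots is \emph{negligible}, since by Lemma \ref{lem:few}(a) it contributes $O(d^{m-2})$.

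\smallskip
\emph{Step 1: Poles.} Let $3\le j\le n-3$. Consider the $(d-1)^m$ strings with $i_{j+2}=i_2$ whose only entry $1$ is $i_{j+1}$. Their roots have $q=2$, and $de_j=\ord(w_{j+2}-w_2)\ge1$ by Lemma \ref{lem:return}(b) and \eqref{eq:shift}. Only $O(d^{n/2-2})$ of them have period less than $n$. So the negative contributions add up to at most $-pd^{m-1}+O(d^{m-2})$.

\smallskip
\emph{Step 2: Good returns.} Fix $\zeta\in\Omega$ and $j<k$. We claim that the roots at which $j,k$ are good and $x_j-\zeta x_k$ vanishes are negligible. By Lemma \ref{lem:count}, we may assume that $j,k$ are not poles, and it suffices to find four independent vanishing forms. Three are $x_j-\zeta x_k$, $x_{j+1}-x_1$ and $x_{k+1}-x_1$. If $q\ge3$, a fourth is $x_{k+2}-x_1$. If $q=2$, then $\bar w_{j+2}=\bar w_{k+2}$. A fourth form is then $x_{j+2}-x_{k+2}$, or $x_{j+3}-x_1$ if $j+2$ is a pole.

So, up to a negligible set, a root with positive contribution has no good return in $I$, and its string lies in $T$.

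\smallskip
\emph{Step 3: The case $L_2=x_2-x_1$.} Only roots with $q\ge3$ contribute positively, and each contributes at most $\frac12$. A string has $2\lceil r_1/2\rceil$ such roots. Hence
\[
b(V)\le d^m+|T\cap\{i_3=i_4=1\}|-pd^{m-1}+O(d^{m-2}).
\]
For $n=5$ this gives $b(V)\le d+1$. Let $n\ge6$. The pencils with $p=0$ are rows 3--5. The middle term is $O(d^{m-2})$ unless $V$ contains $x_3-x_1$, $x_4-x_1$ or $x_4-x_3$, in which case it is $d^{m-1}$. The first two are rows 1 and 2. The third has $p=2$ unless $n=6$.

\smallskip
\emph{Step 4: An estimate when $x_2-x_1\notin V$.} A \emph{wall} is a nonempty proper subset of $T$ of the form $\{i_l=1\}$. It has $d^{m-1}$ elements, and intersections of distinct walls are negligible. The positions of the entries $1$ are constant off the walls, and they are constant on each wall away from the others. Statements about a wall refer to this general part.

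Let $T_0\subseteq T$ be the set where $r_j$ is even for all $j\in I\cup\{1\}$. By Proposition \ref{prop:code}, the contributing roots with $q=2$ lie over $T_0$. Those with $q\ge3$ lie over $W=T\cap\{i_2=1\}$, which is a wall or is empty. We may assume that the strings off the walls lie in $T_0$, since otherwise $b(V)\le O(d^{m-1})$. Let $s$ be the number of walls other than $W$ that lie outside $T_0$.

Put $\delta=1$ if $J<n-1$ and $V=\langle x_j-\zeta x_k,\ x_{j+1}-x_{k+1}\rangle$ for some $j<k$. Otherwise put $\delta=0$. We claim that the roots with $q=2$ over $T_0$ contribute at most $|T_0|+\delta d^{m-1}+O(d^{m-2})$. By \eqref{eq:shift}, such a root contributes $1+\min\ord(w_{j+1}-w_{k+1})$, where the minimum is over related pairs. Let $j$ be related to $J$.
\begin{itemize}
\item Suppose $J=n-1$. The excess over $1$ is at most $e_{j+1}=O(1/d)$. It occurs only if $j\ge2$ and both $x_{j+2}-x_1$ and $x_{j+3}-x_2$ vanish. These forms span $V$ only in row 7 with $n=6$. So it occurs at $O(d^{m-1})$ roots.
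\item Suppose $J<n-1$. Apart from roots with two poles, an excess requires $x_{l+1}-x_{k+1}$ to vanish for all related $l,k$. These forms and $V$ have rank $4$ unless $\delta=1$. If $\delta=1$, Step 2 leaves the $d^{m-1}$ strings with $i_{j+1}=i_{J+1}$. There the excess is at most $1+\ord(w_{j+2}-w_{J+2})$. This is $1+O(1/d)$ outside a negligible set, by Lemma \ref{lem:count} if $J+2<n$ and by Lemma \ref{lem:poles} if $J+2=n$.
\end{itemize}
This proves the claim.

Next we add up all the roots over a general string of $W$, ignoring the excess just counted. We have $r_1\le3$ on $W$, because $\dim V=2$.
\begin{itemize}
\item If $r_1=1$, there are two roots, with $q=3$. As above, each contributes at most $1+O(1/d)$ outside a negligible set. By \eqref{eq:shift}, each contributes at most $\frac12$ if there is a related pair $j,k$ with $r_j>0=r_k$ on $W$.
\item If $r_1=2$, then $V$ contains $x_3-x_1$ or $x_3-x_2$. The two roots with $q=4$ contribute at most $\frac12$ each. The root with $q=2$ contributes only if $2\notin I$.
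\item If $r_1=3$, then $V$ contains $x_4-x_1$ or $x_4-x_2$, and $J=4$. The four roots have $q=5$ and contribute at most $\frac12$ each.
\end{itemize}
Accordingly, put $\varepsilon=1$ if $W\ne\emptyset$ and one of the following holds, and put $\varepsilon=0$ otherwise:
\begin{enumerate}
\item[(A)] for all related $j,k$, on $W$ we have $r_j=0$ if and only if $r_k=0$;
\item[(B)] $x_3-x_1\in V$ and $2\notin I$;
\item[(C)] $I\subseteq\{1,2,3,4\}$.
\end{enumerate}
We have shown that
\begin{equation}\label{eq:score}
b(V)\le d^m+(\varepsilon+\delta-s-p)\,d^{m-1}+O(d^{m-2}).
\end{equation}

\smallskip
\emph{Step 5: The cases where $\varepsilon+\delta\ge s+p$.} Two facts follow from the definition of $T_0$.
\begin{enumerate}
\item[(i)] If $j\in I\cap[2,n-2]$ and $j+1\notin I$, then $\{i_{j+1}=1\}$ is counted in $s$, unless $x_{j+2}-x_1\in V$. It differs from every other wall.
\item[(ii)] If $n-2,n-1\in I$, then $\{i_{n-1}=1\}$ is counted in $s$, unless $n-1$ is related to $1$ or $x_{n-1}-x_2\in V$.
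\end{enumerate}
By (i), $s\ge1$ whenever $J<n-1$. So $s\ge\delta$ always, and \eqref{eq:score} settles $n=5$. Let $n\ge6$ and assume $\varepsilon+\delta\ge s+p$. Then $p\le\varepsilon\le1$. Note that $\varepsilon=0$ if $1$ and $2$ are related, since $W$ is then empty.

\emph{Suppose $\delta=1$}, with $j<k$ as in its definition. If $k=2$, then $\varepsilon=0$ and $p=1$, which is excluded. So $3\le k\le n-3$, and $\varepsilon=s=p=1$. This forces $k=n-3$, and either $j=1$ or $(j,k)=(2,3)$. If $j=1$, then (i) at the index $2$ forces $n=6$, or $n=7$ and $\zeta=1$. If $(j,k)=(2,3)$, then $n=6$. The wall $\{i_3=1\}$ lies outside $T_0$, so it equals $W$, and $\zeta=1$. All these pencils are listed.

\emph{Suppose $\delta=0$ and $J<n-1$.} Then $\varepsilon=1$ and $p=0$. So $I=\{1,2,n-2\}$ and $1,2$ are related, a contradiction.

\emph{Suppose $J=n-1$ and $p=1$.} Then $s=0$ and $\varepsilon=1$. Let $j\in I\cap[3,n-3]$. If $j+1\in I$, then $j=n-3$. Since $s=0$, each of $n-2$ and $n-1$ must then be related to $1$ or $2$. These two relations span $V$, contradicting $j\in I$. So (i) gives $x_{j+2}-x_1\in V$. Condition (A) for the pair $1,j+2$ would make $j+3$ related to $1$ or $2$, again contradicting $j\in I$. Condition (C) fails. So (B) holds, $j=3$, $n=6$, and $V=\langle x_3-x_1,x_5-x_1\rangle$.

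\emph{Suppose $J=n-1$ and $p=0$.} Then $I\subseteq\{1,2,n-2,n-1\}$, and (B) and (C) fail. If $2\notin I$, then $V$ is in row 6. If $1$ is related to $2$ or to $n-1$, and $2\in I$, then $\varepsilon=0$, and $s\ge1$ by (i). If the related pairs are $\{1,n-2\}$ and $\{2,n-1\}$, then $x_{n-1}-x_2\notin V$, since $V$ is not in row 7. So (A) fails, and $s\ge1$ by (ii). Finally, let $I=\{2,n-2,n-1\}$. Then $s\ge1$ by (i). Either $s\ge2$ by (ii), or $x_{n-1}-x_2\in V$ and (A) fails for the pair $n-2,n-1$. Each case is a contradiction.
\end{proof}

\subsection{The extra pencils for $n=6,7$}\label{sec:extra}
Where $\bar x_j=\zeta\bar x_k\in\Omega$, the function $(x_j-\zeta x_k)/(x_{j+1}-x_{k+1})$ has the order of $y_{j+1}y_{k+1}/t$. Also $(x_3-x_1)/(x_5-x_1)=y_5/y_3$. Two positions can be filled with blocks in $\lambda=d^2-d+1$ ways if $q=2$, and in $d(d-1)$ ways if $q\ge3$. Proposition \ref{prop:code} therefore gives at least the following numbers of zeros.
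\[
\begin{array}{c|c|c|c|c|c}
n&\text{function}&q=2&q=3&q=4&q=5\\\hline
6&(x_3-\zeta x_1)/(x_4-x_2),\ \zeta\ne1&(d-1)\lambda&d(d-1)&&\\
6&(x_3-x_1)/(x_4-x_2)&d\lambda-1&&d(d-1)&\\
6&(x_3-x_2)/(x_4-x_3)&(d-1)\lambda&&d(d-1)&\\
6&(x_3-x_1)/(x_5-x_1)&d(d-1)^2&&(d-1)^2&2(d-1)\\
7&(x_4-x_1)/(x_5-x_2)&d(d-1)\lambda&d(d-1)^2&&2d(d-1)
\end{array}
\]
In the second line we have removed the root of period $2$.

For $n=6$ we have $H=d^2+1$, and each total is at least $(d-1)H$. For the remaining pencil $\langle x_4-x_3,x_2-x_1\rangle$, the roots with $q=3,5,6$ contribute $d(d-1)$, $2(d-1)$ and $1$. The poles contribute $-\sum_Re_3=1-d$. So $b(V)=d^2$, and the degree is $(d-1)H$. All these degrees exceed that of row 2.

For $n=7$ the total is $d(d-1)(d^2+2)$, which exceeds the degree $d(d-1)(d^2+1)$ of row 1. So none of the extra pencils has minimal degree.

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:list}]
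Irreducibility is Corollary \ref{cor:irr}. Let $\psi$ have minimal degree. By row 1, $\deg\psi\le(d-1)H\le h$. By Proposition \ref{prop:linear}, $\psi$ is given by a pencil $V$, and
\[
b(V)\ge h-(d-1)H=H-\mu(n).
\]
The right side is $d+1$ for $n=5$, and $d^m+O(d^{m-2})$ for $n\ge6$. By Proposition \ref{prop:binomial}, $V$ is binomial.

For $n=5$, Proposition \ref{prop:enum} gives $b(V)=d+1$, so $\deg\psi=d(d-1)$. For $n\ge6$, Proposition \ref{prop:enum} and Section \ref{sec:extra} show that $V$ is in Table \ref{tab}. The least entry of the table is $1-d$ if $\mu(n)=1$ or $\mu(n/2)=-1$. It is $-1$ if $\mu(n)=0$ and $\mu(n/2)=1$, and it is $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forget}]
For $n=5$, row 1 is minimal. Let $n\ge6$. A cross-ratio of four finite points of the cycle is a ratio of coprime quadratic forms. By Observation \ref{obs:grid}, it is not a ratio of linear forms on $C$. A cross-ratio involving $\infty$ is given by a pencil $\langle x_j-x_k,x_j-x_l\rangle$. The pencils of this kind in Table \ref{tab} are rows 1--4 with $\zeta=1$, whose entries are $0$ and $(d-1)\mu(n/2)$. Comparing with Theorem \ref{thm:main} gives the result.
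\end{proof}

\begin{thebibliography}{Kiw25}
\bibitem[BM]{BM} W. D. Brownawell and D. W. Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. 100 (1986).
\bibitem[DP]{DP} J. R. Doyle and B. Poonen, \emph{Gonality of dynatomic curves and strong uniform boundedness of preperiodic points}, Compos. Math. 156 (2020).
\bibitem[DM]{DM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).
\bibitem[Eps]{Eps} A. L. Epstein, \emph{Bounded hyperbolic components of quadratic rational maps}, Ergodic Theory Dynam. Systems 20 (2000).
\bibitem[Fre]{Fre} G. Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. 85 (1994).
\bibitem[HLU]{HLU} J. Hotchkiss, C. C. Lau and B. Ullery, \emph{The gonality of complete intersection curves}, arXiv:1706.08169.
\bibitem[JX]{JX} Z. Ji and J. Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.
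\bibitem[Kho]{Kho} A. G. Khovanskii, \emph{Fewnomials}, Transl. Math. Monogr. 88, Amer. Math. Soc., 1991.
\bibitem[Kiw14]{Kiw14} J. Kiwi, \emph{Puiseux series dynamics of quadratic rational maps}, Israel J. Math. 201 (2014).
\bibitem[Kiw25]{Kiw25} J. Kiwi, \emph{Asymptotics of transversality in periodic curves of quadratic rational maps}, arXiv:2501.13738.
\bibitem[KR]{KR} J. Kiwi and M. Rees, \emph{Counting hyperbolic components}, J. Lond. Math. Soc. 88 (2013).
\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Lectures on linear series}, arXiv:alg-geom/9408011.
\bibitem[LSS]{LSS} G. Levin, W. Shen and S. van Strien, \emph{Transversality for critical relations of families of rational maps: an elementary proof}, in New Trends in One-Dimensional Dynamics, Springer, 2019.
\bibitem[Mil]{Mil} J. Milnor, \emph{On rational maps with two critical points}, Experiment. Math. 9 (2000).
\bibitem[NP]{NP} H. Nie and K. M. Pilgrim, \emph{Bounded hyperbolic components of bicritical rational maps}, arXiv:1903.08873.
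\bibitem[Ram]{Ram} R. Ramadas, \emph{Moduli spaces of quadratic maps: arithmetic and geometry}, arXiv:2205.07349.
\bibitem[RS]{RS} R. Ramadas and R. Silversmith, \emph{Equations at infinity for critical-orbit-relation families of rational maps}, arXiv:2008.10095.
\bibitem[Sti]{Sti} J. Stimson, \emph{Degree two rational maps with a periodic critical point}, Ph.D. thesis, University of Liverpool, 1993.
\end{thebibliography}
\end{document}
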